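# Convergence rates of explicitly correlated configuration interaction for atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves basis-set convergence rates for the electronic Schrödinger equation with any number of electrons. For an atom, the ground-state energy computed from orbitals of angular momentum at most $L$ has error $(c+o(1))L^{-3}$, with an explicit constant $c$. Enriching the orbital products with one pair correlation factor per configuration lowers the error to $O(L^{-8+\varepsilon})$, for every eigenvalue below the essential spectrum. The variational method therefore exceeds the rate $L^{-7}$ predicted for explicit correlation by perturbation theory. The same bound holds for molecules, where it reads $O(K^{-8/3+\varepsilon})$ for $K$ orbitals. Any algebraic order is reached with finitely many universal few-body factors. No regularity of the exact wave function is assumed.

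## 1 Introduction

Configuration interaction (CI) approximates the eigenfunctions of an atom or molecule by antisymmetrised products of one-electron functions, called orbitals. When all products are kept, the only error comes from the truncation of the orbital basis. For atoms, this truncation is traditionally measured by the largest angular momentum $L$ in the basis.

The accuracy of CI is limited by the cusps of the wave function at points where two electrons meet [14]. For helium, Schwartz [20] found an energy error of order $L^{-3}$ in second-order perturbation theory, and Hill [12] derived the corresponding law for the variational energy. Goddard [9] proved it for the helium ground state under regularity assumptions on the exact solution. The law now underlies standard basis-set extrapolations [11]. The cusp also governs the decay of the natural occupation numbers, as proved by Sobolev [22].

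The usual remedy is to put the interelectronic distance into the trial functions, as in Hylleraas-CI [21] and the R12 and F12 methods [10, 15, 24]. Their expected energy error is $L^{-7}$. This prediction goes back to the perturbative partial-wave analyses of Kutzelnigg [15] and of Kutzelnigg and Morgan [16]. We know of no proof that an explicitly correlated orbital method attains it for the exact eigenvalues of a many-electron system.

The available regularity theory stops short of that rate. Dividing by a universal factor makes the wave function $C^{1,\theta}$ [13], or $C^{1,1}$ for a better factor, and no universal factor can do more [7]. Yserentant [26] proved mixed first-order regularity of such a quotient, and Flad, Hackbusch and Schneider [5] studied the approximation of correlation factors under asymptotic smoothness assumptions. Near an isolated two-particle collision, the wave function has the form $A+rB$ with $A$ and $B$ analytic [8]. That description does not cover the places where several collisions occur together, whose study began with Fock [6, 18]. Scholz and Yserentant [19] obtained high orders with a different, nonlinear ansatz, made of anisotropic Gaussians in all electron coordinates.

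We approach the problem with the idea behind the extended virtual element method of Droniou, Manzini and Yemm [4]. They split the solution into a member of a finite-dimensional enrichment space, which the scheme reproduces exactly, and a remainder, which alone enters the error. Their analysis needs no inverse inequality for the enriched spaces. Here this splitting is made separately on each small cell of configuration space, and the pieces are joined by a partition of unity [17]. Pair functions reproduce the wave function to any order on cells that see at most one collision. The other cells fill a volume of order about $L^{-6}$, and on them the gradient is still reproduced to almost first order. These two facts give the exponent $6+2=8$.

We prove the bound $L^{-8+\varepsilon}$ for all atoms and molecules, and a hierarchy of bounds $L^{-(3q+5)+\varepsilon}$ for enrichments involving at most $2q$ electrons. We also prove the $L^{-3}$ law, with its constant, for the non-enriched ground-state energy of every atom.

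Section 2 describes the method and states the results. Section 3 analyses the enriched scheme, Section 4 treats the non-enriched one, and Section 5 lists the remaining questions.

### 1.1 Notation and technicalities

We write $x=(x_1,\dots,x_N)\in\mathbb R^{3N}$, with $N\ge2$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The $L^2$-norm is $\|\cdot\|$ and the $H^s$-norm is $\|\cdot\|_s=\|(1-\Delta)^{s/2}\cdot\|$. The space of homogeneous polynomials of degree $k$ is $\mathbb H_k$, with $\mathbb H_k=\{0\}$ for $k<0$. We fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The notation $a\lesssim b$ means $a\le Cb$, where $C$ does not depend on $L$ or on the centres and radii of the balls involved. It may depend on the molecule, the eigenfunctions under study, and fixed parameters such as $q$, $k$ and $\varepsilon$. Throughout, $L$ is large.

## 2 The enriched configuration interaction method

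### 2.1 Model problem

Fix finitely many nuclei at distinct points $b_\alpha\in\mathbb R^3$, with charges $Z_\alpha>0$. Let $\mathcal P$ be the set of electron–electron and electron–nucleus pairs, and let $r_p(x)$ be the distance between the two particles of $p\in\mathcal P$. The Hamiltonian is

$$
H=-\tfrac12\Delta+V,\qquad V=\sum_{p\in\mathcal P}\frac{\gamma_p}{r_p},
$$

where $\gamma_p=1$ for two electrons and $\gamma_p=-Z_\alpha$ for an electron and the nucleus $\alpha$. Hardy's inequality gives $\|v/r_p\|\lesssim\|\nabla v\|$.

Wave functions take values in the spin space $\mathbb S=(\mathbb C^2)^{\otimes N}$. The antisymmetriser $\mathcal A$ in space and spin is an orthogonal projection in $L^2$ and in $H^1$. We restrict $H$ to its range and denote by $E_1\le E_2\le\dots$ the eigenvalues below the essential spectrum, counted with multiplicity. Each corresponding eigenfunction $\psi$ decays exponentially [3, 25]:

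$$
e^{\kappa\langle x\rangle}\psi\in H^2(\mathbb R^{3N})\quad\text{for some }\kappa>0. \tag{2.1}
$$

A *correlation factor* is a real function $f\in C^\infty([0,\infty))$ such that $f$, $f'$ and $f''$ are bounded and $f'(0)=1$. An example is the Slater factor $f(r)=(1-e^{-\beta r})/\beta$, $\beta>0$, of [24]. Fix such an $f$ and set

$$
J=\sum_{p\in\mathcal P}c_pf(r_p),
$$

with $c_p=\frac12$ for two electrons and $c_p=-Z_\alpha$ otherwise. The functions $J$, $\nabla J$ and $\Delta J-2V$ are bounded. If $H\psi=E\psi$, then $u=e^{-J}\psi$ solves

$$
\Delta u+2\nabla J\cdot\nabla u+(\Delta J-2V+|\nabla J|^2+2E)u=0,
$$

an equation with bounded coefficients. As in [13], interior $W^{2,p}$-estimates on unit balls give

$$
\|e^{-J}\psi\|_{C^{1,\theta}(\mathbb R^{3N})}<\infty\quad\text{for every }\theta\in(0,1). \tag{2.2}
$$

In particular, $\psi$ is bounded and Lipschitz.

### 2.2 Enrichment space

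The basic enrichment set is

$$
\Psi_1=\{1\}\cup\{f(r_p):p\in\mathcal P\}.
$$

Higher orders require functions attached to collisions of more particles.

A *collision* $\mathcal C$ is a partition of the electrons and nuclei into clusters, none of which contains two nuclei. Its *rank* $q$ is the number of particles minus the number of clusters. The configurations in which the particles of each cluster coincide form an affine subspace $\Sigma_{\mathcal C}$ of codimension $3q$. We use orthonormal coordinates $(y,z)$, with $y\in\mathbb R^{3q}$ normal to $\Sigma_{\mathcal C}=\{y=0\}$. The variable $y$ involves at most $2q$ electrons.

A pair is *internal* if its particles lie in the same cluster, and *external* otherwise. Set

$$
V_{\mathcal C}=\sum_{p\text{ internal}}\frac{\gamma_p}{r_p},\qquad w_{\mathcal C}=\sum_{p\text{ internal}}\frac1{r_p}.
$$

These functions depend only on $y$ and are homogeneous of degree $-1$. If $q\ge1$, then $w_{\mathcal C}\gtrsim|y|^{-1}$.

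The next lemma adapts the classical construction of Bers [2]. Its hypothesis on $w$ holds for $w_{\mathcal C}$, both in $\mathbb R^{3q}$ and in $\mathbb R^{3N}$, and for $|x|^{-1}$.

**Lemma 2.1 (Poisson equation with prescribed growth).** *Let $d\ge3$, and let $w\ge0$ satisfy $\int_Bw\lesssim s^{d-1}$ for every ball $B\subset\mathbb R^d$ of radius $s$. Let $a>0$ be a non-integer. If $|T|\le w|x|^{a-1}$, then there is a function $S$ with $\Delta S=T$ in $\mathbb R^d$ and $|S|\lesssim|x|^a$.*

*Proof.* For $j\in\mathbb Z$, let $T_j$ be the restriction of $T$ to $\{2^j\le|x|<2^{j+1}\}$, and let $v_j$ be its Newton potential, so that $\Delta v_j=T_j$. A dyadic decomposition in $|x-\xi|$ gives

$$
|v_j(x)|\lesssim2^{j(a-1)}\int_{|\xi|<2^{j+1}}|x-\xi|^{2-d}w(\xi)\,d\xi\lesssim2^{ja}.
$$

The function $v_j$ is harmonic in $|x|<2^j$. Let $p_j$ be its Taylor polynomial of degree $m=\lfloor a\rfloor$ at the origin, which is harmonic too. Then

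$$
|v_j-p_j|\lesssim2^{ja}\min\big\{(2^{-j}|x|)^{m+1},(2^{-j}|x|)^m\big\}.
$$

Since $m<a<m+1$, the series $S=\sum_j(v_j-p_j)$ converges locally uniformly and has the stated properties. ∎

**Lemma 2.2 (Cluster functions).** *Let $\mathcal C$ have rank $q\ge1$. Put $G_{-1}=\{0\}$ and let $G_0$ be the constants. There are finite-dimensional spaces $G_k\subset H^2_{\rm loc}(\mathbb R^{3q})$, $k\ge1$, such that:*

1. *$G_k$ is invariant under dilations, and each $S\in G_k$ satisfies $|S|\lesssim\omega_k:=|y|^{k-1/2}+|y|^{k+1/2}$;*
2. *$y_iG_{k-1}\subset G_k$ for every $i$, and $V_{\mathcal C}G_{k-1}+G_{k-2}\subset\Delta G_k$;*
3. *for $S\in G_k$, multiplication by $\zeta(|y|)S(y)$ is bounded on $H^1(\mathbb R^{3N})$.*

*For $q=1$, one can take $G_k=\mathbb H_k+|y|\mathbb H_{k-1}$.*

*Proof.* Define recursively

$$
G_k'=\{S:\Delta S\in V_{\mathcal C}G_{k-1}+G_{k-2},\ |S|\lesssim\omega_k\},\qquad G_k=G_k'+\sum_iy_iG_{k-1}.
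$$

Property 1 is immediate. By Liouville's theorem, the kernel of $\Delta$ in $G_k'$ consists of polynomials of degree at most $k$, so $G_k$ is finite-dimensional.

Every $T\in V_{\mathcal C}G_{k-1}+G_{k-2}$ satisfies $|T|\lesssim w_{\mathcal C}\,\omega_k/|y|$. Apply Lemma 2.1 to $T\mathbf 1_{|y|<1}$ with $a=k-\frac12$, and to $T\mathbf 1_{|y|\ge1}$ with $a=k+\frac12$. The sum of the two solutions belongs to $G_k'$. This proves property 2.

A function $S\in G_k'$ is locally bounded and locally satisfies $|\Delta S|\lesssim w_{\mathcal C}\in L^2_{\rm loc}$. Hence $S\in H^2_{\rm loc}$. For $\varphi\in C_c^\infty(\mathbb R^{3N})$ and $\tilde\varphi=\zeta(|y|)\varphi$, integration by parts and Hardy's inequality give

$$
\int|\nabla S|^2|\tilde\varphi|^2\lesssim\int|S||\Delta S||\tilde\varphi|^2+\int|S|^2|\nabla\tilde\varphi|^2\lesssim\|\varphi\|_1^2.
$$

This proves property 3 on $G_k'$. Both this property and local $H^2$-regularity are preserved under multiplication by $y_i$.

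For $q=1$, the potential $V_{\mathcal C}$ is a multiple of $|y|^{-1}$, and only the last inclusion in property 2 needs checking. For $P\in\mathbb H_{k-1}$,

$$
\Delta(|y|P)=|y|^{-1}(2kP+|y|^2\Delta P).
$$

The operator in parentheses multiplies $|y|^{2j}Y$, with $Y\in\mathbb H_\ell$ harmonic, by $2k+2j(2j+2\ell+1)>0$. It is therefore bijective on $\mathbb H_{k-1}$. Thus $\Delta G_k=\mathbb H_{k-2}+|y|^{-1}\mathbb H_{k-1}$, which contains $V_{\mathcal C}G_{k-1}+G_{k-2}$. ∎

For $q,k\ge1$, let $\Psi_{q,k}$ be the union of $\Psi_1$ and the functions $\zeta(|y|)S(y)$, where $\mathcal C$ runs over the collisions of rank between $2$ and $q$, and $S$ runs over fixed bases of $G_1,\dots,G_k$. In particular, $\Psi_{1,k}=\Psi_1$.

The set $\Psi_{q,k}$ is finite. Its cluster functions are analogues of the terms of Fock's expansion [6]. They are universal in the sense that they depend only on the composition of the clusters, and not on the eigenfunction, on $L$, or on the rest of the molecule.

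### 2.3 Orbital spaces

Let $X_L\subset H^1(\mathbb R^3)$ be a family of closed subspaces, and put $R=(\log L)^2$.

**Assumption 2.3 (Approximation by orbitals).** *For every integer $m\ge1$ there is $C_m$ such that, for all $g\in C_c^\infty(B(0,R))$,*

$$
\inf_{\xi\in X_L}\|g-\xi\|_1\le C_m(R/L)^m\|g\|_{m+1}.
$$

**Remark 2.4 (Examples).** The *partial-wave space* consists of all $H^1$-functions whose spherical harmonics about the origin have degree at most $L$. It satisfies Assumption 2.3 because the generators of rotations commute with $\Delta$ and have coefficients bounded by $R$ on $B(0,R)$.

A finite-dimensional example, suitable for any molecule, is the span of the windowed plane waves

$$
\zeta(|x|/R)\,e^{i\pi j\cdot x/(2R)},\qquad j\in\mathbb Z^3,\ |j|\le L.
$$

Here the assumption follows by truncating the Fourier series of $g$ on $(-2R,2R)^3$. The dimension is $K\approx L^3$.

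### 2.4 Formulation of the scheme and main results

Given an enrichment set $\Psi$, let $V_L^\Psi$ be the closure in $H^1$ of

$$
\operatorname{span}\big\{\mathcal A\big(S(x)\,\xi_1(x_1)\cdots\xi_N(x_N)\,\sigma\big):S\in\Psi,\ \xi_i\in X_L,\ \sigma\in\mathbb S\big\}.
$$

The discrete energies are the Rayleigh–Ritz values

$$
E_{n,L}^\Psi=\inf_{\substack{U\subset V_L^\Psi\\ \dim U=n}}\ \max_{v\in U,\ \|v\|=1}\langle v,Hv\rangle.
$$

The choice $\Psi=\{1\}$ is full CI. For $\Psi=\Psi_1$, each configuration carries at most one interelectronic factor, as in Hylleraas-CI [21]. The electron–nucleus factors merely enlarge the orbital basis, and they are redundant for an atom in partial waves. If $\dim X_L=K$, the number of unknowns is at most $|\Psi|(2K)^N$, a fixed multiple of the dimension of full CI.

**Theorem 2.5 (Pair enrichment).** *Under Assumption 2.3, for every molecule, every eigenvalue $E_n$ below the essential spectrum and every $\varepsilon>0$,*

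$$
0\le E_{n,L}^{\Psi_1}-E_n\lesssim L^{-8+\varepsilon}.
$$

*If $K=\dim X_L\lesssim L^3$, the error is $O(K^{-8/3+\varepsilon})$.*

**Theorem 2.6 (Cluster enrichment).** *For every $q\ge1$ and $\varepsilon>0$ there is an integer $k$, depending only on $q$ and $\varepsilon$, such that, in the setting of Theorem 2.5,*

$$
0\le E_{n,L}^{\Psi_{q,k}}-E_n\lesssim L^{-(3q+5)+\varepsilon}.
$$

To state the result without enrichment, define

$$
I(g)=\sum_{i<j}\int_{\mathbb R^{3N-3}}|x_i|^3\,\big|g|_{x_j=x_i}\big|^2,
$$

where the integral is over all electron coordinates except $x_j$.

**Theorem 2.7 (No enrichment).** *Consider an atom with its nucleus at the origin and with $E_1$ below the essential spectrum. Let $X_L$ be the partial-wave space. Then*

$$
\lim_{L\to\infty}L^3\big(E_{1,L}^{\{1\}}-E_1\big)=\frac\pi2\min\{I(\psi):H\psi=E_1\psi,\ \mathcal A\psi=\psi,\ \|\psi\|=1\}.
$$

The limit is positive unless some ground state vanishes on all the sets $\{x_i=x_j\}$. For helium it equals $2\pi^2\int_0^\infty r^5|\psi(re,re)|^2\,dr$, with $e$ any unit vector. This is Hill's constant [12].

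## 3 Convergence analysis

We first split an eigenfunction locally into an enrichment part and a small remainder. Theorem 3.2 turns these local splittings into a global approximation, from which Theorems 2.5 and 2.6 follow.

Let $\mathcal C$ be a collision and $x^0\in\Sigma_{\mathcal C}$. In coordinates $(y,z)$ centred at $x^0$, set

$$
F_k=\sum_{i=0}^kG_i(y)\otimes\mathbb H_{k-i}(z).
$$

For rank zero, set $F_k=\mathbb H_k$ and $V_{\mathcal C}=w_{\mathcal C}=0$. Then $\mathbb H_iF_j\subset F_{i+j}$, and elements of $F_j$ are $O(|x-x^0|^{j-1/2})$ on the unit ball. Moreover, with $F_{-1}=\{0\}$,

$$
V_{\mathcal C}F_{k-1}+F_{k-2}\subset\Delta F_k\qquad(k\ge1). \tag{3.1}
$$

This is classical for rank zero. Otherwise, the left-hand side is spanned by products $T(y)P(z)$ with $T\in V_{\mathcal C}G_{i-1}+G_{i-2}$ and $P\in\mathbb H_{k-i}$. Choose $S\in G_i$ with $\Delta S=T$. Then $TP=\Delta(SP)-S\Delta P$, and $S\Delta P$ is a product of the same type with $i+2$ in place of $i$. Induction on the degree of $P$ proves (3.1).

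**Lemma 3.1 (Local splitting).** *Let $\psi$ be an eigenfunction. Let $x^0\in\Sigma_{\mathcal C}$ and $0<\rho\le1$, and suppose that $r_p\ge\rho$ on $B(x^0,\rho)$ for every external pair $p$. For each $k\ge1$ there is $\Phi\in(F_0+\dots+F_k)\otimes\mathbb S$, with coefficients $O(\rho^{-k-1})$ in fixed bases, such that on $B(x^0,\rho)$*

$$
|\psi-\Phi|\lesssim\Big(\frac{|x-x^0|}\rho\Big)^{k+1/2},\qquad
|\Delta(\psi-\Phi)|\lesssim\frac{w_0}\rho\Big(\frac{|x-x^0|}\rho\Big)^{k-1/2},
$$

*where $w_0=w_{\mathcal C}+|x-x^0|^{-1}$.*

*Proof.* Translate $x^0$ to the origin and rescale the ball to $B=B(0,1)$, keeping the names $\psi$ and $w_0$. The equation becomes

$$
\Delta\psi=2(\rho V_{\mathcal C}+W)\psi,
$$

where $W$ collects the external pairs and the eigenvalue. Each derivative of $W$ is bounded on $B$, uniformly in $x^0$ and $\rho$. We argue for each spin component.

We show by induction that there is $\Phi=\sum_{j\le k}\Phi_j$, with uniformly bounded $\Phi_j\in F_j$, such that $|\psi-\Phi|\lesssim|x|^{k+1/2}$ on $B$. For $k=0$, take $\Phi=\psi(0)$ and use the Lipschitz bound.

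Assume the claim for $k$. Expand $W=\sum_{i\le k}W_i+O(|x|^{k+1})$ with $W_i\in\mathbb H_i$, and put

$$
T=2\rho V_{\mathcal C}\Phi+2\sum_{i+j\le k-1}W_i\Phi_j.
$$

By (3.1) and finite dimensionality, $T=\Delta\tilde\Phi$ for some $\tilde\Phi\in F_1+\dots+F_{k+1}$ with bounded components. The omitted products $W_i\Phi_j$ have $i+j\ge k$, so

$$
|\Delta(\psi-\tilde\Phi)|\lesssim w_0|\psi-\Phi|+|x|^{k-1/2}\lesssim w_0|x|^{k+1/2}\quad\text{on }B. \tag{3.2}
$$

Lemma 2.1, with $a=k+\frac32$, gives $S$ such that $\Delta S=\Delta(\psi-\tilde\Phi)$ on $B$ and $|S|\lesssim|x|^{k+3/2}$. The function $\psi-\tilde\Phi-S$ is bounded and harmonic on $B$. It therefore differs by $O(|x|^{k+2})$ from its Taylor polynomial $P$ of degree $k+1$, which is harmonic and has bounded coefficients.

The function $\tilde\Phi+P$ satisfies the claim for $k+1$, and (3.2) is the required bound on its Laplacian residual. Finally, undo the scaling. By Lemma 2.2(1), dilation by $\rho^{-1}$ maps $F_j$ to itself with norm $O(\rho^{-j-1/2})$. ∎

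**Theorem 3.2 (Approximation error).** *Let $q\ge1$ and $\varepsilon>0$. There is $k=k(q,\varepsilon)$ such that, under Assumption 2.3 and with $\Psi=\Psi_{q,k}$, every eigenfunction $\psi$ with eigenvalue below the essential spectrum satisfies*

$$
\inf_{v\in V_L^\Psi}\|\psi-v\|_1^2\lesssim L^{-(3q+5)+\varepsilon}.
$$

*Proof.* Choose $0<\eta<1/(2q+2)$ so small that

$$
(1-\eta)\big[2(1-\eta)+(3q+3)(1-(q+1)\eta)\big]>3q+5-\varepsilon. \tag{3.3}
$$

Then choose $k$ with $2\eta k-2\ge3q+5$. Set

$$
h=L^{\eta-1},\qquad t_j=h^{1-j\eta}\quad(0\le j\le q+1).
$$

*Step 1: classification of the cells.* Take $\chi\in C_c^\infty((-1,1)^3)$ whose integer translates sum to one. For $\nu\in(\mathbb Z^3)^N$, put

$$
x^\nu=h\nu,\qquad\chi_\nu(x)=\prod_{i=1}^N\chi(x_i/h-\nu_i).
$$

We keep the nodes with $|h\nu_i|\le R/2$ for all $i$. There are $O(R^{3N}h^{-3N})$ of them.

At a node $x^\nu$, join the two particles of a pair $p$ whenever $r_p(x^\nu)\le t_j$. For large $L$, no connected component contains two nuclei. The components thus define a collision $\mathcal C_j$, and

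$$
\operatorname{dist}(x^\nu,\Sigma_{\mathcal C_j})\lesssim t_j.
$$

These partitions become coarser as $j$ increases. Call $\nu$ *regular* if $\mathcal C_{q+1}$ has rank at most $q$, and *exceptional* otherwise.

*Step 2: regular nodes.* The $q+2$ nested partitions have ranks in $\{0,\dots,q\}$. Hence $\mathcal C_j=\mathcal C_{j+1}=:\mathcal C$ for some $j\le q$.

Let $x^0$ be the projection of $x^\nu$ onto $\Sigma_{\mathcal C}$, and put $\rho=t_{j+1}/4$. Every external pair has $r_p(x^\nu)>t_{j+1}$. Since $r_p$ is $\sqrt2$-Lipschitz and $t_j/t_{j+1}=h^\eta\to0$, Lemma 3.1 applies. Let $\Phi_\nu$ be the function it provides, and let $e=\psi-\Phi_\nu$.

On the support of $\chi_\nu$ we have $|x-x^0|/\rho\lesssim h^\eta$, and the integral of $w_0$ over this support is $O(h^{3N-1})$. The identity

$$
\|\nabla(\chi_\nu e)\|^2=\int|\nabla\chi_\nu|^2|e|^2-\operatorname{Re}\int\chi_\nu^2\,\bar e\cdot\Delta e,
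$$

together with $\rho\ge h$, yields

$$
\|\chi_\nu(\psi-\Phi_\nu)\|_1^2\lesssim h^{3N}h^{2\eta k-2}. \tag{3.4}
$$

On the support of $\chi_\nu$, we now write $\Phi_\nu$ as a combination of elements of $\Psi$ with polynomial coefficients. For rank zero, it is a polynomial. For rank at least two, it has the desired form because $\zeta(|y|)=1$ there.

For rank one, $\Phi_\nu=P_0+r_pP_1$ with polynomials $P_0$ and $P_1$. For any integer $m\ge2$, Taylor's formula gives

$$
f(r)=A(r^2)+rB(r^2)+O(r^m),
$$

with polynomials $A$ and $B$ and $B(0)=1$. If $\tilde B$ is a Taylor polynomial of $1/B$ of sufficiently high degree, then

$$
r=\tilde B(r^2)\big(f(r)-A(r^2)\big)+O(r^m),
$$

and the remainder has derivative $O(r^{m-1})$. Substitute the right-hand side, without its remainder, for $r_p$ in $\Phi_\nu$. On the support we have $r_p\lesssim h^{1/2}$ and $\|P_1\|_{C^1}\lesssim h^{-k-1}$. For $m$ large, (3.4) therefore remains valid. Since $r_p^2$ is a polynomial, the new $\Phi_\nu$ has the desired form.

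*Step 3: exceptional nodes.* These nodes lie within distance $O(t_{q+1})$ of finitely many subspaces of codimension at least $3q+3$. Their number is therefore

$$
O\big(R^{3N}t_{q+1}^{3q+3}h^{-3N}\big). \tag{3.5}
$$

With $u=e^{-J}\psi$, set

$$
\Phi_\nu(x)=\psi(x^\nu)\big(1+J(x)-J(x^\nu)\big)+(e^J\nabla u)(x^\nu)\cdot(x-x^\nu).
$$

This is a combination of elements of $\Psi_1$ with polynomial coefficients. The error vanishes at $x^\nu$, and

$$
\nabla(\psi-\Phi_\nu)=\big(\psi-\psi(x^\nu)\big)\nabla J+e^J\nabla u-(e^J\nabla u)(x^\nu).
$$

By (2.2) with $\theta=1-\eta$, this gradient is $O(h^{1-\eta})$ within distance $O(h)$ of $x^\nu$. Hence

$$
\|\chi_\nu(\psi-\Phi_\nu)\|_1^2\lesssim h^{3N}h^{2(1-\eta)}. \tag{3.6}
$$

*Step 4: gluing.* Put $\Phi=\sum_\nu\chi_\nu\Phi_\nu$. Then

$$
\psi-\Phi=\Big(1-\sum_\nu\chi_\nu\Big)\psi+\sum_\nu\chi_\nu(\psi-\Phi_\nu).
$$

The first term vanishes for $|x|\le R/4$. By (2.1), its $H^1$-norm is $O(h^{-1}e^{-\kappa R/4})$, which decays faster than every power of $L$. The supports of the $\chi_\nu$ have bounded overlap, so (3.4)–(3.6) and (3.3) give

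$$
\|\psi-\Phi\|_1^2\lesssim R^{3N}\big(h^{3q+5}+h^{2(1-\eta)}t_{q+1}^{3q+3}\big)\lesssim L^{-(3q+5)+\varepsilon}. \tag{3.7}
$$

*Step 5: expansion in orbitals.* Expand the polynomial coefficients in monomials. This expresses $\Phi$ as a sum of $O(h^{-C_1})$ terms of the form

$$
S(x)\,g_1(x_1)\cdots g_N(x_N)\,\sigma,\qquad g_i(x_i)=\chi(x_i/h-\nu_i)\,x_i^{\alpha_i},
$$

with $S\in\Psi$, $|\sigma|\lesssim h^{-C_1}$ and $|\alpha_i|\le C_1$, for a fixed $C_1$.

Each $g_i$ is supported in $B(0,R)$ and satisfies $\|g_i\|_{m+1}\lesssim R^{C_1}h^{-m-1}$ for every $m\ge0$. Since $Lh=L^\eta$, Assumption 2.3 gives, for any fixed $m\ge1$, orbitals $\xi_i\in X_L$ with

$$
\|g_i-\xi_i\|_1\lesssim R^{m+C_1}h^{-1}L^{-\eta m}.
$$

Replace each $g_i$ by $\xi_i$, and call the resulting function $\Phi_L$. Multiplication by each $S\in\Psi$ is bounded on $H^1$, and the $H^1$-norm of a tensor product is at most the product of the $H^1$-norms. A telescoping sum therefore gives

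$$
\|\Phi-\Phi_L\|_1\lesssim R^{m}h^{-C_2}L^{-\eta m},
$$

where the exponent $C_2$ does not depend on $m$. For large $m$, the square of this quantity is smaller than the right-hand side of (3.7).

Finally, $\mathcal A\Phi_L\in V_L^\Psi$ and $\|\psi-\mathcal A\Phi_L\|_1\le\|\psi-\Phi_L\|_1$. ∎

**Remark 3.3 (Role of the enrichment).** The functions $\Phi_\nu$ on neighbouring cells need not have compatible coefficients. Only the remainders $\psi-\Phi_\nu$ enter (3.7), and Step 5 uses only polynomial bounds on the coefficients. Thus, as in [4], the argument requires no inverse inequality for the enriched space. Nor does it require a stable basis of that space.

*Proof of Theorems 2.5 and 2.6.* We use the standard Ritz argument [23]. The lower bounds follow from the min–max principle.

Choose $\mu$ so that $a(v,v')=\langle v,(H+\mu)v'\rangle$ is an inner product equivalent to that of $H^1$. Let $\Pi$ be the $a$-orthogonal projection onto $V_L^\Psi$, and let $U$ be the span of the first $n$ eigenfunctions. Put

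$$
\delta=\max_{\psi\in U,\ \|\psi\|=1}\|\psi-\Pi\psi\|_1.
$$

Theorem 3.2, applied to a basis of $U$, gives $\delta^2\lesssim L^{-(3q+5)+\varepsilon}$.

For a normalised $\psi\in U$, we have $a(\Pi\psi,\Pi\psi)\le E_n+\mu$. With $\psi'=(H+\mu)^{-1}\psi\in U$,

$$
|\langle\psi,\psi-\Pi\psi\rangle|=|a(\psi'-\Pi\psi',\psi-\Pi\psi)|\lesssim\delta^2.
$$

Hence $\|\Pi\psi\|^2\ge1-C\delta^2$. For large $L$, the space $\Pi U$ has dimension $n$, and

$$
E_{n,L}^\Psi+\mu\le\frac{E_n+\mu}{1-C\delta^2}.
$$

This proves Theorem 2.6. Theorem 2.5 is the case $q=1$, since $\Psi_{1,k}=\Psi_1$. ∎

## 4 The non-enriched scheme

In this section there is one nucleus, at the origin. Write $\hat x_i=x_i/|x_i|$ and $r_{ij}=|x_i-x_j|$. Let $Q_i$ be the projection onto spherical harmonics of degree greater than $L$ in $\hat x_i$, and set

$$
Q=1-\prod_i(1-Q_i).
$$

These projections commute with each other, with $\Delta$, and with functions of the radii $|x_i|$. They are orthogonal in every $H^s$, and $\|QF\|_s^2\le\sum_i\|Q_iF\|_s^2$. The full CI space consists of the antisymmetric $H^1$-functions annihilated by $Q$.

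Put $\|g\|_*=\|\langle x\rangle^2g\|_2$. The eigenvalues of the spherical Laplacian give

$$
\big\||x_i|^{-1}Q_iv\big\|\le L^{-1}\|\nabla v\|,\qquad\big\||x_i|Q_iF\big\|\le L^{-1}\big\||x_i|^2\nabla F\big\|.
$$

Combining these by duality gives the first estimate below. The second follows by applying the spherical Laplacian to $g$:

$$
\|QF\|_{-1}\lesssim L^{-2}\big\||x|^2\nabla F\big\|,\qquad\|Qg\|\lesssim L^{-2}\|g\|_*. \tag{4.1}
$$

**Lemma 4.1 (Partial-wave tail of the Coulomb interaction).** *If $\|g\|_*<\infty$, then*

$$
\|Q(g/r_{ij})\|_{-1}\lesssim L^{-3/2}\|g\|_*, \tag{4.2}
$$

*and*

$$
\lim_{L\to\infty}L^3\Big\|Q\sum_{i<j}\frac g{r_{ij}}\Big\|_{-1}^2=\frac\pi4I(g). \tag{4.3}
$$

*Proof.* Write $r=r_{ij}$ and split $1/r=\zeta(Lr)/r+(1-\zeta(Lr))/r$. We use Hardy's inequality and the embedding $H^2(\mathbb R^3)\subset L^\infty$ in the variable $x_i-x_j$. They give

$$
\|\zeta(Lr)g/r\|_{-1}\lesssim\|g\mathbf 1_{r<2/L}\|\lesssim L^{-3/2}\|g\|_*
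$$

and

$$
\big\||x|^2\nabla\big((1-\zeta(Lr))g/r\big)\big\|\lesssim\big\||x|^2gr^{-2}\mathbf 1_{r>1/L}\big\|+\big\||x|^2r^{-1}\nabla g\big\|\lesssim L^{1/2}\|g\|_*.
$$

Together with (4.1), these prove (4.2).

The same embedding gives $I(g)\lesssim\|g\|_*^2$. By (4.2) and density, it suffices to prove (4.3) when $g$ is smooth, is supported in $|x|\le s_0$, and has degree at most $D$ in every $\hat x_i$, for some fixed $s_0$ and $D$.

Consider the pair $(1,2)$, and set

$$
g_0=g(x_1,x_1,x_3,\dots,x_N),\qquad\tilde g=g_0\,\zeta\big(|x_2|/(2s_0)\big).
$$

Since $g-\tilde g$ vanishes on $x_1=x_2$, the function $(g-\tilde g)/r_{12}$ belongs to $H^1$ and has compact support. By (4.1), it contributes only $O(L^{-2})$ to the norm in (4.3). We may thus replace $g/r_{12}$ by $F=\tilde g/r_{12}$, and do likewise for the other pairs.

Let $s_<$ and $s_>$ be the smaller and larger of $|x_1|$ and $|x_2|$, and let $\mathsf P_\ell$ be the Legendre polynomials. The classical expansions are

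$$
\frac1{r_{12}}=\sum_\ell k_\ell\mathsf P_\ell(\hat x_1\cdot\hat x_2),\qquad r_{12}=\sum_\ell m_\ell\mathsf P_\ell(\hat x_1\cdot\hat x_2),
$$

with

$$
k_\ell=\frac{s_<^\ell}{s_>^{\ell+1}},\qquad m_\ell=\frac{s_<^{\ell+2}}{(2\ell+3)s_>^{\ell+1}}-\frac{s_<^\ell}{(2\ell-1)s_>^{\ell-1}}.
$$

The function $F^\ell=\tilde gk_\ell\mathsf P_\ell$ has degree exactly $\ell$ in $\hat x_2$. Its degrees in $\hat x_1$ lie in $[\ell-2D,\ell+2D]$, and its other degrees are at most $D$. For $L>5D$, it follows that $QF^\ell=F^\ell$ if $\ell>L$, and $QF^\ell=0$ if $\ell\le L-2D$.

In every nonzero $QF^\ell$, both electrons of the pair have degree greater than $D$. The contributions of different pairs are therefore orthogonal in $H^{-1}$. Those of different $\ell$ are orthogonal as well. With $\tau_L=\|Q_2F\|_{-1}^2$, we obtain

$$
\tau_L\le\|QF\|_{-1}^2\le\tau_{L-2D}.
$$

It remains to compute $\tau_L$. Since $\Delta r_{12}=4/r_{12}$,

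$$
(1-\Delta)(r_{12}\tilde g)=-4F+G,\qquad G=r_{12}(1-\Delta)\tilde g-2\nabla r_{12}\cdot\nabla\tilde g.
$$

The function $G$ belongs to $H^1$ and has compact support. By (4.1) and (4.2),

$$
\tau_L=-\tfrac14\langle Q_2F,r_{12}\tilde g\rangle+O(L^{-7/2}).
$$

For $\ell\ge2$, direct integration in $s=|x_2|$ gives

$$
\int_0^\infty k_\ell m_\ell\,s^2\,ds=-\frac{6|x_1|^3}{(2\ell-1)(2\ell+3)}\Big(\frac1{2\ell+5}+\frac1{2\ell-3}\Big)=-\frac{3|x_1|^3}{2\ell^3}\big(1+O(\ell^{-1})\big).
$$

The cut-off in $\tilde g$ changes this integral by an exponentially small amount, because it acts only where $s\ge2s_0\ge2|x_1|$. Using $\int_{S^2}\mathsf P_\ell^2=4\pi/(2\ell+1)$, we conclude that

$$
\tau_L=\frac{3\pi}4\sum_{\ell>L}\ell^{-4}\int|x_1|^3|g_0|^2+o(L^{-3})=\frac\pi{4L^3}\int|x_1|^3|g_0|^2+o(L^{-3}).
$$

Summing over the pairs proves (4.3). ∎

*Proof of Theorem 2.7.* Write $E=E_1$, and let $\psi$ be a ground state. By (2.1), $\|\psi\|_*<\infty$, so $\|Q\psi\|=O(L^{-2})$. We have

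$$
(1-\Delta)\psi=(1+2E)\psi-2V\psi.
$$

The nuclear potential commutes with $Q$, and Hardy's inequality gives $\|Q\psi/|x_i|\|_{-1}\lesssim\|Q\psi\|$. Hence

$$
\|Q\psi\|_1=2\Big\|Q\sum_{i<j}\frac\psi{r_{ij}}\Big\|_{-1}+O(L^{-2}).
$$

Lemma 4.1 and $|\langle Q\psi,VQ\psi\rangle|\lesssim\|Q\psi\|_1\|Q\psi\|$ now yield

$$
\langle Q\psi,(H-E)Q\psi\rangle=\tfrac12\|Q\psi\|_1^2+O(L^{-7/2})=\tfrac\pi2I(\psi)L^{-3}+o(L^{-3}). \tag{4.4}
$$

This holds uniformly on bounded subsets of the finite-dimensional ground-state space.

For the upper bound, take a normalised $\psi$ and the trial function $v=\psi-Q\psi$. Then $\|v\|\to1$, and $\langle v,(H-E)v\rangle$ equals the left-hand side of (4.4). Minimising over $\psi$ gives the claimed upper limit.

For the lower bound, take a normalised $v$ in the CI space with energy at most $E_{1,L}^{\{1\}}+L^{-4}$. Write $v=\psi+e$, with $\psi$ in the ground-state space and $e$ orthogonal to it. The spectral gap and the upper bound give

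$$
\|e\|_1^2\lesssim\langle e,(H-E)e\rangle=\langle v,(H-E)v\rangle\lesssim L^{-3}.
$$

In particular, $\|\psi\|\to1$. Put $e_0=(1-Q)e$, so that $e=e_0-Q\psi$. Since $Q$ commutes with $\Delta$,

$$
\langle e,(H-E)e\rangle=\langle e_0,(H-E)e_0\rangle+\langle Q\psi,(H-E)Q\psi\rangle-2\operatorname{Re}\langle e_0,VQ\psi\rangle.
$$

The first term is nonnegative because $e_0$ is antisymmetric. The last is $O(\|e_0\|_1\|Q\psi\|)=O(L^{-7/2})$. Equation (4.4) gives the matching lower limit. ∎

## 5 Conclusions

For atoms in partial waves, the non-enriched ground-state energy obeys the $L^{-3}$ law with an explicit constant. One pair factor per configuration improves the error to $O(L^{-8+\varepsilon})$. The enriched estimate holds for all molecules and all eigenvalues below the essential spectrum, and finitely many universal cluster factors raise the order beyond any given value.

The results concern the fully variational scheme, with free orbital amplitudes in front of each factor. They do not cover the fixed-reference ansatz and auxiliary approximations of production F12 codes, and Assumption 2.3 has not been checked for the standard Gaussian basis families. The constants depend on the number of electrons, and the cluster functions of rank two and higher are defined by Poisson equations rather than in closed form. We have not proved that the exponents $3q+5$ are optimal. For $q=1$ and $N\ge4$, the term $r_{12}r_{34}$ at two simultaneous collisions suggests that $8$ cannot be improved in general.
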